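\documentclass{llncs}
\usepackage{amssymb,amsmath}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\pcr}{\operatorname{pcr}}
\newenvironment{proofof}[1]{\par\addvspace\topsep\noindent
{\bf Proof #1:} \ignorespaces }{\qed}

\begin{document}

\title{The Crossing Number Is Nearly Linear\\ in the Pair Crossing Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Suppose that a graph has a drawing in which only $k$ pairs of edges cross, each pair any number of times. How many crossings are needed to draw the graph? Pach and T\'oth asked whether $k$ crossings always suffice, and the best bound we know of is $O(k^{3/2})$. We prove that $O(k\log^4 k)$ crossings suffice. Thus the crossing number and the pair crossing number agree up to a polylogarithmic factor. Our redrawing leaves all vertices and all uncrossed edges in place, so it applies to partially embedded graphs, and it works on every fixed surface. The proof is elementary and uses no separator theorem.
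\end{abstract}

\section{Introduction}
\label{sec:intro}

Many drawing problems say which pairs of edges may cross, but not how often. In a simultaneous planar drawing of two graphs, for example, the only crossings allowed are between a private edge of the first graph and a private edge of the second. Chan et al.~\cite{CFGLMS} proved that if such a drawing exists, then there is one in which no pair crosses more than $24$ times, and they asked how often two edges can be forced to cross. Frati, Hoffmann, and Kusters~\cite{FHK} lowered $24$ to $16$. Nothing of this kind is true when the allowed pairs form an arbitrary set. Kratochv\'il and Matou\v{s}ek~\cite{KrM} constructed drawings that must keep exponentially many crossings unless some new pair of edges is allowed to cross.

What can be achieved if new pairs \emph{are} allowed is one of the basic questions about crossing numbers. The \emph{crossing number} $\crn(G)$ is the smallest number of crossings in a drawing of $G$ in the plane. The \emph{pair crossing number} $\pcr(G)$ is the smallest number of pairs of edges that cross in such a drawing. Clearly $\pcr(G)\le\crn(G)$, and Pach and T\'oth~\cite{PT00} asked whether equality always holds. The obvious argument fails. Two edges that cross twice can exchange their parts between the two crossings, and this lowers the number of crossings, but it may raise the number of crossing pairs.

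A sequence of papers has brought the upper bound on $\crn(G)$ from $O(\pcr(G)^2)$ down to $O(\pcr(G)^{3/2})$. In this paper we bring the exponent down to $1$, at the price of a polylogarithmic factor.

\subsection{Redrawing Results}

We prove the following results.

\begin{theorem}[Redrawing in the Plane]\label{thm:main}
Let $\Gamma$ be a drawing of a graph $G$ in the plane in which $k\ge2$ pairs of edges cross. Then $G$ has a drawing with $O(k\log^4k)$ crossings. In this drawing, all vertices and all edges that are uncrossed in $\Gamma$ are drawn as in $\Gamma$, and these edges remain uncrossed. In particular, if $\pcr(G)\ge2$, then
\[
\crn(G)=O\bigl(\pcr(G)\log^4\pcr(G)\bigr).
\]
\end{theorem}

The constant is absolute, and the bound depends neither on the size of $G$ nor on its degrees. So every lower bound on the crossing number is also a lower bound on the pair crossing number, up to a polylogarithmic factor. The theorem does not decide whether the two numbers are equal, or whether they are within a constant factor of each other.

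\begin{theorem}[Redrawing on a Surface]\label{thm:surface}
Theorem~\ref{thm:main} holds on every closed surface of Euler genus $g$, orientable or not, with a bound of $O((g+1)^{4/3}\,k\log^4k)$ crossings.
\end{theorem}

Since uncrossed edges stay in place, we also obtain a version with crossings of the theorem of Chan et al.\ on partially embedded graphs.

\begin{corollary}[Extending a Partial Drawing]\label{cor:peg}
Let $\cal H$ be a straight-line planar drawing of a nonempty subgraph $H$ of $G$. Suppose that $\cal H$ extends to a drawing of $G$ in which the edges of $H$ are uncrossed and $k\ge2$ pairs of edges cross. Then $\cal H$ extends to a poly-line drawing of $G$ with $O(k\log^4k)$ crossings in which the edges of $H$ are uncrossed, and in which every edge has at most $72|V(H)|$ bends between any two consecutive vertices or crossings on it.
\end{corollary}

\subsection{Related Work}

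Write $k=\pcr(G)$. Pach and T\'oth~\cite{PT00} proved that $\crn(G)\le2k^2$. This was improved to $O(k^2/\log k)$ by Valtr~\cite{V05} and to $O(k^2/\log^2k)$ by T\'oth~\cite{T08}. T\'oth~\cite{T13} then introduced an approach based on separators in string graphs, which gave $O(k^{7/4}\log^{3/2}k)$. Better separators and refinements of this approach led to the bounds $O(k^{3/2}\log^2k)$ of Matou\v{s}ek~\cite{M14}, $O(k^{3/2}\log k)$ of Karl and T\'oth~\cite{KT}, and $O(k^{3/2})$ of Sol\'e Pi~\cite{SP}. The exponent $3/2$ is a natural limit of the approach, which removes about $\sqrt k$ edges and may pay about $k$ crossings to put each of them back.

Kolman and Matou\v{s}ek~\cite{KoM} showed that $\crn(G)=O(\log^3n\,(k+\sum_v\deg(v)^2))$ for graphs with $n$ vertices. This is nearly linear in $k$ when $k$ is at least about $\sum_v\deg(v)^2$, but the additive term can be arbitrarily larger than $k$. For the odd crossing number, which counts the pairs that cross an odd number of times, Pelsmajer, Schaefer, and \v{S}tefankovi\v{c}~\cite{PSS} showed that equality with the crossing number fails. Schaefer's survey~\cite{Survey} describes these and many other variants.

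Several of our ingredients have precedents. Rerouting curves close to a fixed connected set is the method of Pach and Wenger~\cite{PW}, which is also the basis of~\cite{CFGLMS}. Redrawing inside a thin window around one edge was used by Schaefer and \v{S}tefankovi\v{c}~\cite{SS} in their work on string graphs. Our division into stages is modeled on cuttings of arrangements of lines and segments~\cite{CF,CS}, and Lemma~\ref{lem:lists} is a variant of the analysis of the greedy set cover algorithm~\cite{Ch}. The proofs of Theorems~\ref{thm:main} and~\ref{thm:surface} do not rely on any of these results.

\subsection{Graph Drawing Terminology}

Graphs are finite and simple. In a \emph{drawing}, the vertices are distinct points and the edges are simple polygonal curves that pass through no vertex. Apart from common endpoints, the edges have finitely many intersection points, and each of these is a proper \emph{crossing} of exactly two strands. Adjacent edges may cross, and such pairs count as crossing pairs.

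In intermediate drawings we let an edge cross itself. Deleting loops removes these crossings without creating new ones. We fix an orientation of every edge, and words such as ``first'' and ``last'' refer to this orientation.

A \emph{disk} is a closed topological disk, and a \emph{chord} is a simple curve inside it that joins two boundary points. Any $d$ pairs of distinct boundary points can be joined by chords with at most $\binom d2$ crossings.

\section{Redrawing in the Plane}\label{sec:plane}

In this section we prove Theorem~\ref{thm:main}. The basic operation is simple. We surround an arc of an edge by a thin disk, and we let every edge that meets the disk go directly from its first entry to its last exit. If $d$ edges cross the arc, then at most $d^2$ crossings remain in the disk, however many there were before. The price is that the old edges are cut into \emph{pieces}, which still cross each other outside the disks.

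We work in stages. At the start of a stage every piece is crossed by at most $r$ edges, and the stage lowers this bound to $r/16$. Up to logarithmic factors, we can afford $k/r^2$ disks and $k/r$ pieces that are crossed by about $r$ edges. The difficulty is to keep the number of pieces under control, because all pieces of an edge may be crossed by the same edges. A loss of a constant factor in each stage would accumulate to a power of $k$.

We therefore keep two kinds of pieces. \emph{Dormant} pieces belong to edges that were crossed by few edges from the start, and the others are \emph{active}. Crossings with dormant pieces are handled by plain cutting. This creates many active pieces, but their number depends only on the dormant ones. Crossings among active pieces are handled by building a network of disks and routing along its boundary. This at most doubles the number of pieces, while $r$ drops by a factor of $16$.

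We define the basic operation in Section~\ref{sec:bypass} and explain how to choose the disks in Section~\ref{sec:lists}. The two kinds of crossings are treated in Sections~\ref{sec:dormant} and~\ref{sec:network}, and Section~\ref{sec:proof} contains the accounting.

\subsection{Pieces and Bypasses}\label{sec:bypass}

A \emph{state} consists of a drawing of $G$, in which edges may cross themselves, and a finite set of \emph{pieces}. A piece is an open arc of an edge, and no end of a piece is a crossing. Pieces of the same edge are simple and disjoint. We require that at every crossing either both strands lie in pieces or neither does. A crossing of the second kind is \emph{settled}. The \emph{degree} of a piece $P$ is the number of edges that have a piece crossing $P$.

A state \emph{refines} an older state if each of its pieces is a subarc of an old piece of the same edge, called its \emph{parent}. The degree of a piece is at most the degree of its parent. The \emph{cost} of a refinement is the increase in the number of settled crossings.

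In all our refinements, the new curves lie arbitrarily close to compact subarcs of pieces, and only parts of edges between such subarcs are replaced. Hence the vertices and the uncrossed edges of $\Gamma$, which will contain no pieces, are never moved or crossed.

A \emph{lane} is a compact subarc of a piece that contains at least one crossing and does not end at a crossing. Let $\gamma_1,\dots,\gamma_s$ be pairwise disjoint lanes, in pieces of degrees $d_1,\dots,d_s$. Surround them by disjoint thin disks $D_1,\dots,D_s$. We choose $D_i$ so that the drawing meets it only within pieces, namely in a slight prolongation of $\gamma_i$ and in one short transversal for each crossing on $\gamma_i$. Then at most $d_i+1$ edges meet $D_i$.

To \emph{bypass} the lanes, we reroute every edge as follows. Walk along the edge from its first endpoint. On entering a disk, take a chord to the point where the old curve leaves this disk for the last time, and continue along the old curve from there. The new pieces are the surviving parts of the old pieces outside the disks.

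\begin{lemma}\label{lem:bypass}
Bypassing gives a refinement of cost at most $\sum_id_i^2$. At most $4d_i$ ends of pieces lie on $\partial D_i$. Every end of a new piece is an end of its parent or lies on the boundary of a disk. A piece that begins on $\partial D_i$ begins where the old curve of its edge left $D_i$ for the last time.
\end{lemma}

\begin{proof}
The walk moves forward along the old curve, so it never returns to a disk that it has left. Hence $D_i$ contains at most $d_i+1$ chords. They have at most $2(d_i+1)\le4d_i$ endpoints and can be drawn with at most $\binom{d_i+1}2\le d_i^2$ crossings. The chords meet no piece, and outside the disks we only deleted parts of the drawing. The statements about the ends follow from the definition of the walk.
\qed
\end{proof}

\subsection{Shortening Lists}\label{sec:lists}

Both of our main lemmas choose their lanes by the following game. We are given a finite set $U$ whose elements have positive weights, and finitely many lists, each consisting of distinct elements of $U$. We may \emph{pick} any element $Q$ that occurs in some list. This deletes $Q$ and all later entries from every list that contains $Q$. After each pick, an adversary may delete further entries and may reorder the lists.

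\begin{lemma}\label{lem:lists}
Let the total weight of $U$ be $K$, let the total length of the lists be at most $Z\ge1$, and let $\tau>0$. We can make every list shorter than $\tau$ by picks of total weight at most $(2K/\tau)(1+\ln Z)$.
\end{lemma}

\begin{proof}
Call a list \emph{long} if it has at least $\tau$ entries, and let $X$ be the total length of the long lists. Lists never grow, so $X$ never increases. Write $\lambda(Q)$ for the weight of $Q$, and $\delta(Q)$ for the number of entries that picking $Q$ would delete from long lists. A long list of length $x$ contributes $x(x+1)/2\ge\tau x/2$ to $\sum_Q\delta(Q)$. So as long as $X>0$, there is an element $Q$ with
\[
\delta(Q)\ \ge\ \lambda(Q)\,\frac{\tau X}{2K},
\]
and we pick it. This multiplies $X$ by at most $\exp(-\lambda(Q)\tau/(2K))$. Initially $X\le Z$, and $X\ge1$ before the last pick. Hence all picks but the last have total weight at most $(2K/\tau)\ln Z$. The last pick has weight at most $2K/\tau$, because $\delta(Q)\le X$.
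\qed
\end{proof}

From now on, $N$ is an upper bound on the number of pieces, and
\[
\ell=1+\ln(4N^2).
\]

\subsection{Cutting at Pieces of Small Degree}\label{sec:dormant}

The next lemma will be applied to the set of dormant pieces.

\begin{lemma}\label{lem:dormant}
Consider a state with at most $N$ pieces and a set $\cal D$ of its pieces. Suppose that each $Q\in\cal D$ has a weight $\lambda(Q)$ with $\max\{1,\deg Q\}\le\lambda(Q)\le\rho$, and that the total weight is $K\le N$. Let $\tau>0$ and $\Lambda=2K\ell/\tau$. Then there is a refinement of cost at most $\rho\Lambda$ in which
\begin{enumerate}
\item[$(i)$] all but at most $4\Lambda$ pieces are equal to their parents, and
\item[$(ii)$] every piece is crossed by fewer than $\tau$ of the pieces of $\cal D$ that survive unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We first select pairwise disjoint pieces of $\cal D$, without changing the drawing. A piece of $\cal D$ is \emph{free} if it is not selected and crosses no selected piece.

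We mark the following places on the edges as \emph{starts}: the beginning of every piece, and, for every $Q\in\cal D$ and every edge $e$ that crosses $Q$, the last crossing of $e$ with $Q$, regarded as a place on $e$. There are at most $N+K\le2N$ starts. The \emph{probe} of a start $z$ is the open arc that runs forward from $z$ until it reaches a crossing with a selected piece or the end of its own piece. The list of a probe consists of the free pieces that cross it, in the order of their first crossings. The lists have total length at most $2N^2$.

We play the game of Lemma~\ref{lem:lists} with $U=\cal D$, and we select each element $Q$ that is picked. Since $Q$ is free at that moment, the selected pieces stay disjoint. Every probe that crosses $Q$ now ends at its first crossing with $Q$, so $Q$ and all later entries leave its list. Further entries may disappear, and none are added. The rules of the game are therefore obeyed. We obtain selected pieces of total weight at most $\Lambda$ such that every probe is crossed by fewer than $\tau$ free pieces.

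In each selected piece choose a lane that contains all of its crossings, and bypass these lanes. By Lemma~\ref{lem:bypass} the cost is at most $\sum\lambda(Q)^2\le\rho\Lambda$, where the sum is over the selected pieces. A piece that differs from its parent has an end on a disk, and there are at most $4\Lambda$ such ends. This proves $(i)$.

For $(ii)$, a piece of $\cal D$ that survives unchanged meets no disk, so it is free. Now consider a new piece $P$ that has a crossing. It is not part of a selected piece, since all crossings of a selected piece lie in its disk. So $P$ begins either where its parent begins, or just after the last crossing of its edge with a selected piece. Since $P$ avoids the disks, it is contained in a probe. Hence fewer than $\tau$ free pieces cross it.
\qed
\end{proof}

\subsection{Routing along a Network}\label{sec:network}

The following lemma is the heart of the proof. It makes crossings among the pieces of a set $\cal A$ rare, but in contrast to Lemma~\ref{lem:dormant}, it leaves at most two parts of each piece.

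\begin{lemma}\label{lem:network}
Consider a state with at most $N$ pieces, all of degree at most $r$, where $r\ge1$. Let $\cal A$ be a set of $n$ of its pieces, let $\tau>0$, and let $\nu=4n\ell/\tau$. Then there is a refinement of cost at most $62\,\nu r^2$ in which
\begin{enumerate}
\item[$(i)$] every old piece is the parent of at most two pieces, and at most $7\nu r$ old pieces are the parent of two, and
\item[$(ii)$] every piece with a parent in $\cal A$ is crossed by fewer than $\tau$ pieces with a parent in $\cal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout the proof, ``parent'' refers to the given state. In the first step we choose disks that cut off, at both ends of each piece of $\cal A$, a part that crosses few other such parts. In the second step we add strips between the disks. In the third step we remove all pieces that run from the boundary of the resulting network to its boundary.

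\smallskip\noindent\emph{Step 1: disks.}
We choose disjoint lanes, again without changing the drawing. For each $P\in\cal A$ and each of its two ends $z$, the \emph{feeler} from $z$ is the longest open subarc of $P$ that has $z$ as an end and meets none of the lanes chosen so far. There are $2n$ feelers; the two feelers of a piece may coincide as arcs. The list of a feeler consists of the feelers that cross it, in the order of their first crossings as seen from $z$, with ties broken arbitrarily. The lists have total length at most $4N^2$.

We play the game of Lemma~\ref{lem:lists}, where $U$ is the set of feelers and all weights are $1$. When a feeler $Q$ is picked, we choose as a new lane a compact subarc of $Q$ that contains all crossings on $Q$. It is disjoint from the earlier lanes. Every feeler that crossed $Q$ now ends at its first crossing with $Q$, so $Q$ and all later entries leave its list. Feelers only shrink, so no entries are added. Hence, after at most $\nu$ picks, every feeler is crossed by fewer than $\tau$ feelers.

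We bypass the lanes, at a cost of at most $\nu r^2$. Let $W$ be the union of the disks. From now on the following holds:
\begin{itemize}
\item[$(*)$] Every piece avoids $W$, and each of its ends is an end of its parent or lies on $\partial W$.
\end{itemize}

\noindent\emph{Step 2: strips.}
We will enlarge $W$. It always remains a compact surface with boundary, so $\partial W$ is a disjoint union of circles. A \emph{mark} is a point of $\partial W$ that is an end of a piece, or was one at an earlier time. Initially there are at most $4\nu r$ marks.

A piece is \emph{inner} if both of its ends lie on $\partial W$. An inner piece is \emph{short} if its ends lie on the same circle and one of the two arcs of this circle between them has at most $8r$ marks in its interior. Otherwise it is \emph{long}.

As long as there is a long piece $P$, we do the following. Take a thin rectangular strip along $P$ that meets $W$ exactly in its two short sides, which contain no marks other than the ends of $P$. The drawing meets the strip only in $P$ and in short transversals, and these belong to at most $r$ other edges. Reroute each of these edges by a chord from its first entry into the strip to its last exit, draw $P$ as a chord as well, and add the strip to $W$. The new pieces are the surviving parts of pieces outside $W$. This costs at most $\binom{r+1}2\le r^2$, creates at most $2r$ marks, and preserves $(*)$. The only marks that disappear are the two ends of $P$.

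We claim that at most $5\nu$ strips are added. Each strip is of one of two types.
\begin{itemize}
\item A \emph{joining} strip has its ends on different circles. These circles belong to different components of $W$. Indeed, $P$ leaves a circle on the side that does not contain its component of $W$, and by the Jordan curve theorem it cannot reach any other circle of that component. So the number $\mu$ of joining strips is at most $\nu$.
\item A \emph{splitting} strip has both ends on one circle, and it replaces this circle by two. Since $P$ is long, each of the two has more than $8r$ marks.
\end{itemize}
Call a circle \emph{rich} if it has more than $8r$ marks. A splitting strip increases the number of rich circles by one, and a joining strip decreases it by at most two. After $s$ splitting and $\mu$ joining strips there are at most $4\nu r+2r(s+\mu)$ marks. Counting rich circles gives
\[
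s-2\mu\ \le\ \frac{4\nu r+2r(s+\mu)}{8r},
\]
so $6s\le4\nu+18\mu\le22\nu$. Thus $s\le4\nu$ at all times, which proves the claim.

Step 2 therefore ends, at a cost of at most $5\nu r^2$, and with at most $14\nu r$ marks. Each mark is an end of at most one piece, so there are at most $7\nu r$ inner pieces. All of them are short.

\smallskip\noindent\emph{Step 3: routing along the boundary.}
Take a thin collar along $\partial W$, outside $W$. The drawing meets it only in one radial segment for each end of a piece on $\partial W$. Give each inner piece its own distance from $\partial W$ within the collar. Replace the piece by a curve that goes out radially from one of its ends to this distance, runs parallel to an arc of $\partial W$ with at most $8r$ interior marks, and returns radially to the other end. These curves are not pieces. The remaining pieces keep their radial segments as parts of their edges, but we shorten the pieces so that they end at the outer rim of the collar.

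The parallel parts lie at different distances and do not cross each other, and neither do the radial segments. Each parallel part crosses at most one radial segment for every mark that it passes. So all new crossings are settled, and there are at most $8r\cdot7\nu r=56\,\nu r^2$ of them. The total cost of the three steps is at most $62\,\nu r^2$.

By $(*)$, every remaining piece shares an end with its parent. So a parent has at most two remaining pieces. If it has two, then both had an end at a mark, and this can happen for at most $7\nu r$ parents. This proves $(i)$. A remaining piece with a parent in $\cal A$ avoids the lanes of Step 1, so it lies in the feeler from an end that it shares with its parent. Different pieces lie in different feelers, and $(ii)$ follows.
\qed
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first note that $2k^2$ crossings can always be achieved. At most $2k$ edges are crossed. On each of them take the arc from its first to its last crossing. The union of these arcs is a plane graph whose vertices are the crossings. Surround a spanning tree of each of its components by a thin disk. Each crossed edge meets just one disk, and we replace its part between the first entry and the last exit by a chord. This leaves at most $\binom{2k}2$ crossings. We may therefore assume that $k$ is larger than a suitable absolute constant.

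\smallskip\noindent\emph{Setup.}
The initial state is $\Gamma$, with the interiors of the crossed edges as its pieces. Let $d(e)$ be the number of edges that cross $e$ in $\Gamma$. The \emph{class} of a crossed edge $e$ is the least integer $c(e)\ge0$ with $d(e)\le16^{c(e)}$. Since $\sum_ed(e)=2k$, we have
\begin{equation}\label{eq:classes}
\sum_e16^{c(e)}\ \le\ 32k,
\end{equation}
where the sum is over the crossed edges. The class $c(P)$ of a piece $P$ is the class of its edge. Degrees do not increase under refinement, so $\deg P\le16^{c(P)}$ at all times.

Put $N=k^2$, so that $\ell=\Theta(\log k)$. Let $J$ be the largest class. As $d(e)\le k$, we have $J+1\le\ell$. Let $t$ be the least integer with $2^t\ge40\ell$, and put
\[
F=64k\cdot2^t=O(k\ell).
\]

We perform stages $j=J,J-1,\dots,0$. Every piece is either \emph{dormant} or \emph{active}, and initially all pieces are dormant. At the start of stage $j$ we measure the dormant pieces by
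\[
\Phi_j=\sum_{P\text{ dormant}}16^{c(P)}\cdot2^{\min\{t,\;j-c(P)\}}.
\]
The second factor pays in advance for the doubling of $P$ during the last $t$ stages in which it is dormant. We maintain the following invariants at the start of stage $j$, where $r=16^j$:
\begin{enumerate}
\item[(a)] every dormant piece has class at most $j$, and every active piece has degree at most $r$;
\item[(b)] there are at most $40\,\ell F/r$ active pieces;
\item[(c)] $\Phi_j\le F/2+(J-j)F/(2\ell)$, and hence $\Phi_j\le F$.
\end{enumerate}
For $j=J$ they hold by~(\ref{eq:classes}).

\smallskip\noindent\emph{One stage.}
Let $\tau=r/32$. Stage $j$ consists of three operations. Throughout, there will be at most $F$ dormant pieces and at most $600\,\ell F$ active ones. Since $\ell F=O(k\log^2k)$ and $k$ is large, the number of pieces and the weight $K$ below are at most $N$, as the lemmas require.

First, we make all dormant pieces of class $j$ active. By (c) there are at most $F/r$ of them.

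Second, we apply Lemma~\ref{lem:dormant} to the set $\cal D$ of the remaining dormant pieces, with $\lambda(P)=16^{c(P)}$ and $\rho=r/16$. Here $K\le\Phi_j\le F$, so $\Lambda\le64\,\ell F/r$, and the cost is at most $4\ell F$. The pieces of $\cal D$ that survive unchanged stay dormant, and all other pieces of the new state are active. The number $n$ of active pieces now satisfies
\[
n\ \le\ \frac{40\,\ell F}r+\frac Fr+\frac{256\,\ell F}r\ \le\ \frac{300\,\ell F}r .
\]

Third, we apply Lemma~\ref{lem:network} to the set $\cal A$ of active pieces. All degrees are at most $r$ by (a). We have
\[
\nu=\frac{128\,n\ell}r\ \le\ \frac{38400\,\ell^2F}{r^2},
\]
so the cost is $O(\ell^2F)$. Each new piece is dormant or active according to its parent.

\smallskip\noindent\emph{The invariants.}
We check them for $j-1$. The dormant pieces have class at most $j-1$. An active piece is crossed by fewer than $\tau$ active pieces, by Lemma~\ref{lem:network}$(ii)$. After the second operation its parent was crossed by fewer than $\tau$ dormant pieces, by Lemma~\ref{lem:dormant}$(ii)$, so the dormant pieces that cross it now belong to fewer than $\tau$ edges. Its degree is therefore less than $2\tau=r/16$. This proves (a).

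By Lemma~\ref{lem:network}$(i)$, the number of active pieces is at most
\[
2n\ \le\ \frac{600\,\ell F}r\ \le\ \frac{40\,\ell F}{r/16},
\]
which proves (b).

For (c), the first two operations only remove dormant pieces. Consider a piece $P$ that is dormant before the third operation. If $j-c(P)\le t$, then each of the at most two pieces with parent $P$ contributes to $\Phi_{j-1}$ half of what $P$ contributes to $\Phi_j$. If $j-c(P)>t$, then each of them contributes the same as $P$, namely
\[
16^{c(P)}\,2^t\ \le\ 16^{\,j-t-1}\,2^t\ =\ \frac r{16\cdot8^t}.
\]
At most $7\nu r$ pieces are the parent of two. Since $8^t\ge64000\,\ell^3$, we get
\begin{equation}\label{eq:growth}
\Phi_{j-1}-\Phi_j\ \le\ \frac{7\nu r^2}{16\cdot8^t}\ \le\ \frac{16800\,\ell^2F}{8^t}\ \le\ \frac F{2\ell}.
\end{equation}
This proves (c).

\smallskip\noindent\emph{Conclusion.}
After stage $0$ there are no dormant pieces, and every active piece has degree less than $1/16$. So no two pieces cross, and all crossings are settled. Initially none was settled. There are at most $\ell$ stages, each of cost $O(\ell^2F)$, so the final drawing has $O(\ell^3F)=O(k\log^4k)$ crossings. Deleting the loops of edges that cross themselves completes the proof. \qed

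\medskip\noindent{\bf Remark 1.}
The exponent $4$ can be replaced by $3+\varepsilon$ for any $\varepsilon>0$. Use a larger constant $B$ in place of $16$, with $\tau=r/(2B)$. The right-hand side of~(\ref{eq:growth}) then needs $(B/2)^t$ to be of order $\ell^3$, so $2^t=O(\ell^{3/\log_2(B/2)})$. All other estimates change only by factors that depend on $B$.

\medskip\noindent{\bf Remark 2.}
The new drawing lies in an arbitrarily small neighborhood of $\Gamma$. Every edge keeps a short segment at each of its endpoints, so the rotation system is preserved as well.

\section{Other Surfaces and Partially Embedded Graphs}\label{sec:other}

Planarity entered the proof of Theorem~\ref{thm:main} in only one place, the count of the strips in Lemma~\ref{lem:network}. On other surfaces the genus limits the number of exceptions.

\begin{proofof}{of Theorem~\ref{thm:surface}}
On a surface, Step 2 of Lemma~\ref{lem:network} can produce strips that neither join two components of $W$ nor split a circle into two. Such a strip either connects two circles of the same component, or is attached to one circle with a twist. It raises the Euler genus of its component by two or by one, respectively. The Euler genera of the components of $W$ sum to at most $g$, and no strip decreases this sum. So there are at most $g$ strips of this kind.

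Each of them decreases the number of rich circles by at most two, so we may count them with the joining strips. All bounds of the lemma then hold with $\nu+g$ in place of $\nu$. If Step 1 chooses no lane, then the state is not changed at all. Otherwise $\nu\ge1$, and $\nu+g\le(g+1)\nu$. Hence Lemma~\ref{lem:network} holds with $\nu=4(g+1)n\ell/\tau$.

The bound of $2k^2$ crossings holds on every surface, with the same proof. So we may assume that $g\le k$ and that $k$ is large. In Section~\ref{sec:proof}, let $t$ be the least integer with $2^t\ge40\ell(g+1)^{1/3}$. Then $\Phi_{j-1}-\Phi_j\le F/(2\ell)$ still holds, and $F=O((g+1)^{1/3}k\ell)$. The number of pieces is $O(\ell F)$, which is still at most $k^2$. Each stage costs $O((g+1)\ell^2F)$, and the total is $O((g+1)^{4/3}k\ell^4)$.
\end{proofof}

\medskip
For the corollary we use the following result of Chan et al.~\cite[Theorem~1]{CFGLMS}. If a planar graph has an embedding that extends a straight-line planar drawing $\cal H$ of a subgraph $H$, then this embedding is realized by a drawing that extends $\cal H$ and has at most $72|V(H)|$ bends per edge.

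\begin{proofof}{of Corollary~\ref{cor:peg}}
Among the drawings of $G$ that extend $\cal H$ and leave the edges of $H$ uncrossed, take one with the fewest crossings. By Theorem~\ref{thm:main} it has $O(k\log^4k)$ crossings. No two edges have two points in common. Otherwise at least one of the two points is a crossing, so neither edge is in $H$, and exchanging the parts between the two points and deleting loops would lower the number of crossings.

Turning the crossings into vertices therefore gives a simple planar graph, with an embedding that extends $\cal H$. We draw it by the result above. The rotation at each new vertex is preserved, so the new vertices can be turned back into crossings.
\end{proofof}

\section{Open Questions}

The question of Pach and T\'oth, whether $\crn(G)=\pcr(G)$ for all graphs, is not settled here. A natural next step is to prove that $\crn(G)=O(\pcr(G))$. Our logarithmic factors come from the two uses of Lemma~\ref{lem:lists}, from the doubling of dormant pieces, and from the number of stages. The last of these seems the hardest to remove.

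Second, can the bound of Theorem~\ref{thm:surface} be made independent of the genus? It would suffice to prove Lemma~\ref{lem:network}, up to polylogarithmic factors, on all surfaces at once.

Third, our bounds count all crossings together, whereas the bounds of~\cite{CFGLMS,FHK} hold for each pair of edges. Suppose that every edge of a drawing is crossed by at most $d$ other edges. Is there a drawing in which every edge has only $d\,\log^{O(1)}d$ crossings?

\begin{thebibliography}{99}

\bibitem{CFGLMS}
T.~M. Chan, F.~Frati, C.~Gutwenger, A.~Lubiw, P.~Mutzel, and M.~Schaefer.
Drawing partially embedded and simultaneously planar graphs.
arXiv:1410.8205, 2014.

\bibitem{CF}
B.~Chazelle and J.~Friedman.
A deterministic view of random sampling and its use in geometry.
\emph{Combinatorica} 10, 1990.

\bibitem{Ch}
V.~Chv\'atal.
A greedy heuristic for the set-covering problem.
\emph{Math. Oper. Res.} 4, 1979.

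\bibitem{CS}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.} 4, 1989.

\bibitem{FHK}
F.~Frati, M.~Hoffmann, and V.~Kusters.
Simultaneous embeddings with few bends and crossings.
arXiv:1508.07921, 2015.

\bibitem{KT}
J.~Karl and G.~T\'oth.
A slightly better bound on the crossing number in terms of the pair-crossing number.
Preprint, 2021.

\bibitem{KoM}
P.~Kolman and J.~Matou\v{s}ek.
Crossing number, pair-crossing number, and expansion.
\emph{J. Combin. Theory Ser. B} 92, 2004.

\bibitem{KrM}
J.~Kratochv\'il and J.~Matou\v{s}ek.
String graphs requiring exponential representations.
\emph{J. Combin. Theory Ser. B} 53, 1991.

\bibitem{M14}
J.~Matou\v{s}ek.
Near-optimal separators in string graphs.
\emph{Combin. Probab. Comput.} 23, 2014.

\bibitem{PT00}
J.~Pach and G.~T\'oth.
Which crossing number is it anyway?
\emph{J. Combin. Theory Ser. B} 80, 2000.

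\bibitem{PW}
J.~Pach and R.~Wenger.
Embedding planar graphs at fixed vertex locations.
\emph{Graphs Combin.} 17, 2001.

\bibitem{PSS}
M.~J. Pelsmajer, M.~Schaefer, and D.~\v{S}tefankovi\v{c}.
Odd crossing number and crossing number are not the same.
\emph{Discrete Comput. Geom.} 39, 2008.

\bibitem{Survey}
M.~Schaefer.
The graph crossing number and its variants: a survey.
\emph{Electron. J. Combin.}, Dynamic Survey DS21.

\bibitem{SS}
M.~Schaefer and D.~\v{S}tefankovi\v{c}.
Decidability of string graphs.
\emph{J. Comput. System Sci.} 68, 2004.

\bibitem{SP}
O.~Sol\'e Pi.
Pair crossing number, cutwidth, and good drawings on arbitrary point sets.
\emph{Discrete Comput. Geom.} 73, 2025.

\bibitem{T08}
G.~T\'oth.
Note on the pair-crossing number and the odd-crossing number.
\emph{Discrete Comput. Geom.} 39, 2008.

\bibitem{T13}
G.~T\'oth.
A better bound for the pair-crossing number.
In \emph{Thirty Essays on Geometric Graph Theory}, Springer, 2013.

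\bibitem{V05}
P.~Valtr.
On the pair-crossing number.
In \emph{Combinatorial and Computational Geometry}, MSRI Publ. 52, 2005.

\end{thebibliography}

\end{document}
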